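\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Prime number theorems for time changes of horocycle flows]{On prime number theorems and effective disjointness for time changes of horocycle flows}
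\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conjectures of Margulis and Shah predict that every orbit of the horocycle flow on a compact quotient equidistributes when it is sampled at prime or at polynomial times. We prove both statements for all smooth time changes of this flow outside a countable union of sets of infinite codimension. They hold for every starting point, with a power saving. If the surface has no small eigenvalues, the error is $O(N^{3/4+\eps})$ along the primes up to $N$, and $O(N^{1/2+\eps})$ along every real polynomial of degree at least two. For the same time changes, the product of any finite number of distinct rescalings equidistributes from every point at the rate of a single horocycle flow. This is an effective form, with the optimal exponent, of a disjointness theorem of Kanigowski, Lema\'nczyk and Ulcigrai. The proofs rest on a decoupling inequality in the space of time changes.
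\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The horocycle flow on a compact hyperbolic surface is the model example of a parabolic flow. It is uniquely ergodic \cite{Fu}, its orbits equidistribute at a polynomial rate \cite{Bu,FF}, and its joinings are algebraic \cite{Ra1}. The simplest way to leave the homogeneous setting is to keep the orbits and change the speed along them. Ratner \cite{Ra2} showed that smooth time changes retain much of the rigidity of the original flow. Kanigowski, Lema\'nczyk and Ulcigrai \cite{KLU} discovered that they can even behave better. For a large class of smooth time changes they proved that distinct rescalings are disjoint, and they deduced M\"obius orthogonality, uniformly in the starting point. Flaminio and Forni \cite{FF2} extended this to all non-trivial, sufficiently smooth time changes. For recent results on disjointness of rescalings of other parabolic flows, see \cite{BU}.

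These theorems are qualitative. Moreover, M\"obius orthogonality is a first step towards a harder question: how is an orbit distributed at prime times? The ergodic theorems of Bourgain \cite{Bo} and Wierdl \cite{Wi} treat almost every orbit, along primes and along polynomials. For the horocycle flow, Margulis \cite{Ma} and Shah \cite{Sh} asked about \emph{every} orbit, and their conjectures are open. Venkatesh \cite{Ve} proved equidistribution at the times $n^{1+\delta}$ for small $\delta$, and the range $\delta<1/13$ was reached in \cite{FFT}. On non-compact quotients, non-periodic orbits are dense at the times $n^{2-\delta}$ \cite{KR}. In the direction of primes, we have M\"obius orthogonality \cite{BSZ}, non-concentration on the modular surface \cite{SU}, density at almost prime times \cite{Mc}, and equidistribution at products of two primes for arithmetic lattices \cite{FKR}. Prime number theorems for all orbits are known for some other smooth systems, among them nilsystems \cite{GT} and analytic skew products on the torus \cite{KLR}.

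In this paper we prove the analogues of both conjectures for typical time changes of horocycle flows (Theorem~\ref{t:primes}), together with a sharp effective version of disjointness of rescalings (Theorem~\ref{t:resc}). As far as we know, these statements were not available for a single smooth time change. Both follow from one general estimate (Theorem~\ref{t:main}).

\subsection*{Typical time changes}
Let $G=PSL(2,\R)$, let $\Gamma<G$ be a cocompact lattice, and let $\mu$ be the Haar probability measure on $M=G/\Gamma$. The horocycle and geodesic flows are the left actions of
\[
h_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad g_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad\text{so that}\quad g_sh_t=h_{e^st}g_s.
\]
Let $\lambda_1$ be the smallest positive Laplace eigenvalue of the hyperbolic surface (or orbifold) $\Sigma=PSO(2)\backslash M$. Put
\[
\sigma=\tfrac12+\sqrt{\max(\tfrac14-\lambda_1,0)},\qquad \kappa=\frac{1-\sigma}{2}\in(0,\tfrac14].
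\]
Thus $\sigma=1/2$ and $\kappa=1/4$ when $\lambda_1\ge1/4$. A positive function $\tau\in C^4(M)$ defines the \emph{time change}
\[
h^\tau_tx=h_{u^\tau(t,x)}x,\qquad\text{where}\quad \int_0^{u^\tau(t,x)}\tau(h_vx)\,dv=t.
\]
This flow preserves the probability measure $\mu^\tau=\tau\mu/\mu(\tau)$.

Take a real orthonormal basis of Laplace eigenfunctions on $\Sigma$. Let $\varphi_1,\varphi_2,\dots$ be its members with eigenvalues $\frac14+\nu_j^2$, $\nu_j\ge1$, regarded as functions on $M$. With $X$ the generator of $(g_s)$, set
\[
E_n=\operatorname{span}_\R\{\varphi_j,\ X\varphi_j:\ j\le n\}.
\]
This is a finite-dimensional space of real-analytic functions of mean zero.

\begin{definition}
A Borel set $\cT$ of positive functions in $C^4(M)$ has \emph{infinite codimension} if for every $D$ there is $n$ such that
\[
\dim_H\big(\cT\cap(\tau_0+E_n)\big)\le\dim E_n-D\qquad\text{for every }\tau_0\in C^4(M).
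\]
A property holds for \emph{typical} $\tau$ if it holds outside a countable union of such sets.
\end{definition}

A typical property is prevalent in the sense of \cite{HSY}, and hence dense, among the positive functions in $C^r(M)$ for each $4\le r\le\infty$. By Fubini's theorem, it also holds almost surely for $\tau=1+\sum_j(a_j\varphi_j+b_jX\varphi_j)$, if the coefficients are independent, have densities and are small enough.

\subsection*{Equidistribution along primes and polynomials}
Below, $p$ runs over the primes and $\pi(N)$ is the number of primes up to $N$.

\begin{theorem}\label{t:primes}
For typical $\tau$ the following holds. Let $P$ be any real polynomial of degree $d\ge1$, or $P(n)=n^d$ with any real $d\ge1$. For every $\eps>0$ there is $C$ such that, for all $f\in C^{12}(M)$, all $x\in M$ and all $N\ge1$,
\begin{align*}
\Big|\sum_{n\le N}f(h^\tau_{P(n)}x)-N\mu^\tau(f)\Big|&\le C\|f\|_{C^{12}}N^{\max(1/2,\,1-d\kappa)+\eps},\\
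\Big|\sum_{p\le N}f(h^\tau_{P(p)}x)-\pi(N)\mu^\tau(f)\Big|&\le C\|f\|_{C^{12}}N^{\max(1/2,\,1-d\kappa)+\eps}.
\end{align*}
\end{theorem}

The exceptional set of time changes depends neither on $P$ nor on $x$. Taking $P(n)=tn$, we get a prime number theorem for every orbit of every map $h^\tau_t$, $t\ne0$. If $\lambda_1\ge1/4$, its error term is $O(N^{3/4+\eps})$. In that case we also get square-root cancellation for all $d\ge2$, in particular along the squares. For a general lattice we get it as soon as $d\ge1/(2\kappa)$.

\subsection*{Effective disjointness of rescalings}
For $\alpha>0$, the \emph{$\alpha$-rescaling} of $(h^\tau_t)$ is the flow $(h^\tau_{\alpha t})$. Two uniquely ergodic flows are disjoint exactly when their product is uniquely ergodic. An effective disjointness theorem is therefore a rate of equidistribution for all orbits of the product.

\begin{theorem}\label{t:resc}
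For typical $\tau$ the following holds. Let $\alpha_1,\dots,\alpha_m>0$ be pairwise distinct. For every $\eps>0$ there is $C$ such that, for all $f_i\in C^{12}(M)$, all $x_i\in M$ and all $T\ge1$,
\[
\Big|\int_0^T\prod_{i=1}^mf_i(h^\tau_{\alpha_it}x_i)\,dt-T\prod_{i=1}^m\mu^\tau(f_i)\Big|\le C\,T^{\sigma+\eps}\prod_{i=1}^m\|f_i\|_{C^{12}}.
\]
\end{theorem}

For smooth $\tau$ the exponent $\sigma$ cannot be lowered, even when $m=1$, by the lower bounds in \cite{FF}. Some time changes must be excluded: the statement fails for $\tau=1$ and $m=2$, because $g_s$ conjugates the rescalings of $(h_t)$. The closest effective result for the horocycle flow itself is the theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}. For arithmetic lattices, it gives a small power saving in the product, for orbits which stay away from the algebraic joinings.

\subsection*{A general estimate}
Let $W$ be a finite complex measure on $\R$, with total variation measure $|W|$ and mass $\|W\|=|W|(\R)$. For $L\ge1$ and $m\ge1$ define
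\[
\|W\|_L=\Big(\sum_{l\in\Z}|W|\big([lL,(l+1)L)\big)^2\Big)^{1/2},\qquad [W]_m=\sup_{L\ge1}L^{-m\kappa}\|W\|_L.
\]

\begin{theorem}\label{t:main}
Let $(W_j)_{j\ge1}$ be any sequence of finite complex measures, with $W_j$ supported in $[0,T_j]$ and $T_j\ge1$. For typical $\tau$ the following holds. Let $m\ge1$, let $\alpha_1,\dots,\alpha_m>0$ be pairwise distinct, and let $\eps>0$. Then there is $C$ such that
\begin{equation}\label{e:main}
\Big|\int\prod_{i=1}^mf_i(h^\tau_{\alpha_it}x_i)\,dW_j(t)\Big|\le C\,(jT_j)^\eps\,[W_j]_m\prod_{i=1}^m\|f_i\|_{C^{12}}
\end{equation}
for all $j$, all $x_i\in M$ and all $f_i\in C^{12}(M)$ with $\mu^\tau(f_i)=0$.
\end{theorem}

The factor $j^\eps$ lets us treat polynomially many measures at each scale. This is how all real polynomials are covered at once in Theorem~\ref{t:primes}.

\subsection*{Consequences for M\"obius orthogonality}
Theorem~\ref{t:main} uses no arithmetic, so it applies to any weight which is fixed in advance.

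\begin{corollary}\label{c:weights}
Let $w:\N\to\mathbb C$ satisfy $|w|\le1$. For typical $\tau$, every $t>0$ and every $\eps>0$ there is $C$ such that
\[
\Big|\sum_{K<n\le N}w(n)f(h^\tau_{tn}x)\Big|\le C\|f\|_{C^{12}}\,N^\eps\Big(\sum_{K<n\le N}|w(n)|\Big)^{1-\kappa}
\]
for all integers $0\le K<N$, all $x\in M$ and all $f\in C^{12}(M)$ with $\mu^\tau(f)=0$.
\end{corollary}

When $w$ is the M\"obius function, this gives a power saving in the uniform orthogonality of \cite{KLU}, for observables of mean zero. The saving holds in \emph{every} interval $(K,N]$ of length at least $N^\delta$, for any fixed $\delta>0$. When $w$ is an indicator function, it shows that all orbits equidistribute along any given increasing sequence of integers of polynomial growth.

\medskip
We stress the limits of these results. The method averages over $\tau$, so it says nothing about a prescribed time change. In particular, the conjectures for the horocycle flow itself remain open. We do not know whether Theorems~\ref{t:primes} and~\ref{t:resc} hold for all non-trivial smooth time changes, and we do not treat non-compact quotients.

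\subsection*{Outline of the paper}
Section~\ref{s:prelim} collects basic estimates. It also states Proposition~\ref{p:approx}, which says that ergodic integrals along finitely many long horocycle arcs can be prescribed by small functions from a fixed space $E_n$. In Section~\ref{s:dec} we use it to prove the decoupling inequality, our main tool. Theorem~\ref{t:main} is deduced in Section~\ref{s:main}. Sections~\ref{s:primes}, \ref{s:resc} and~\ref{s:mob} contain the applications. Proposition~\ref{p:approx} is proved in Appendix~\ref{a:approx}.

\section{Preliminaries: notation and basic estimates}\label{s:prelim}

\subsection{Horocycle flows and their time changes}
We give $M$ a Riemannian metric which comes from a right-invariant metric on $G$, and for which $(h_t)$ has unit speed. Then
\begin{equation}\label{e:lip}
d(h_vx,h_vx')\le C(1+|v|)^2d(x,x').
\end{equation}
Since $M$ is compact and $(h_t)$ has no periodic orbits, there is $c_\Gamma>0$ such that
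\begin{equation}\label{e:free}
c_\Gamma|v|\le d(h_vx,x)\le|v|\qquad\text{for }|v|\le1,\ x\in M.
\end{equation}
Fix $\sigma'\in(\sigma,1)$ and write $\langle t\rangle=\min(|t|,|t|^{\sigma'})$. We use the following form of the equidistribution theorem of Burger \cite{Bu} and Flaminio--Forni \cite{FF}: for all $f\in C^4(M)$, $x\in M$ and $t\in\R$,
\begin{equation}\label{e:burger}
\Big|\int_0^tf(h_vx)\,dv-t\mu(f)\Big|\le C\|f\|_{C^4}\langle t\rangle.
\end{equation}

In Sections~\ref{s:prelim}--\ref{s:main} we work with integers $m,n\ge1$ and a positive function $\tau_0\in C^4(M)$. We give $E=E_n$ the $C^4$ norm $\|\cdot\|$ and a Lebesgue measure $d\xi$. Let $\Omega_r$ be the closed ball of radius $r$ about $0$ in $E$. For $\xi\in E$ put $\tau_\xi=\tau_0+\xi$. We abbreviate $h^{\tau_\xi},u^{\tau_\xi},\mu^{\tau_\xi}$ to $h^\xi,u^\xi,\mu^\xi$, and we set $f^\xi=f-\mu^\xi(f)$. The mean $\bar\tau=\mu(\tau_\xi)$ does not depend on $\xi$. Choose $r_0>0$ so small that
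\begin{equation}\label{e:density}
2^{-1/m}\le\tau_\xi/\tau_0\le2^{1/m}\qquad\text{for }\xi\in\Omega_{2r_0}.
\end{equation}
All parameters $\xi$ will lie in $\Omega_{2r_0}$. Constants denoted by $C$ may depend on $\Gamma,\sigma',m,n,\tau_0$ and on the numbers $k,R,A,\eps$ introduced later. They do not depend on points, times, frequencies or measures $W$.

Applying \eqref{e:burger} to $\tau_\xi$ and to $\xi-\xi'$, we get
\begin{equation}\label{e:u}
|u^\xi(t,x)-t/\bar\tau|\le C\langle t\rangle,\qquad |u^\xi(t,x)-u^{\xi'}(t,x)|\le C\langle t\rangle\|\xi-\xi'\|.
\end{equation}
By \eqref{e:lip}, the integrals of $\tau_\xi$ along the arcs of length $u$ from $x$ and from $x'$ differ by at most $C(1+|u|)^3d(x,x')$. Hence
\begin{equation}\label{e:lip2}
d(h^\xi_tx,h^\xi_{t'}x')\le C|t-t'|+C(1+|t|)^3d(x,x').
\end{equation}

\subsection{Frequency decomposition}
Let $F=(F^\xi)_{\xi\in\Omega_{2r_0}}$ be a family of continuous functions on $M$. We call it \emph{$a$-bounded} if
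\[
\|F^\xi\|_\infty\le a\quad\text{and}\quad\|F^\xi-F^{\xi'}\|_\infty\le a\|\xi-\xi'\|\qquad\text{for all }\xi,\xi'.
\]
We say that its \emph{spectrum} lies in a closed set $K\subset\R$ if, for all $\xi$ and $x$, the Fourier transform of the bounded function $t\mapsto F^\xi(h^\xi_tx)$ is supported in $K$.

Fix an even Schwartz function $\psi$ whose Fourier transform equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $\theta>0$ define the families
\[
(\Pi_\theta f)^\xi(x)=\int f^\xi(h^\xi_tx)\,\theta\psi(\theta t)\,dt,\qquad Q_\theta f=\Pi_{2\theta}f-\Pi_\theta f.
\]
The spectrum of $\Pi_\theta f$ lies in $[-2\theta,2\theta]$. That of $Q_\theta f$ lies in $\{\lambda:\theta\le|\lambda|\le4\theta\}$.

\begin{lemma}\label{l:LP}
Let $\|f\|_{C^4}\le1$. Then $\Pi_\theta f$ is $C\min(1,\theta^{1-\sigma'})$-bounded, and $Q_\theta f$ is $C\min(\theta^{-1},\theta^{1-\sigma'})$-bounded. Moreover, $(\Pi_\theta f)^\xi\to f^\xi$ uniformly as $\theta\to\infty$.
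\end{lemma}

\begin{proof}
Put
\[
I^\xi(t,x)=\int_0^tf^\xi(h^\xi_vx)\,dv=\int_0^{u^\xi(t,x)}(f^\xi\tau_\xi)(h_vx)\,dv.
\]
The function $f^\xi\tau_\xi$ has $\mu$-mean zero, and $\xi\mapsto f^\xi\tau_\xi$ is a bounded Lipschitz map into $C^4(M)$. So \eqref{e:burger} and \eqref{e:u} give
\begin{equation}\label{e:I}
|I^\xi(t,x)|\le C\langle t\rangle,\qquad|I^\xi(t,x)-I^{\xi'}(t,x)|\le C\langle t\rangle\|\xi-\xi'\|.
\end{equation}
Integration by parts yields $(\Pi_\theta f)^\xi=-\int I^\xi(t,\cdot)\,\theta^2\psi'(\theta t)\,dt$. This proves the bound for $\Pi_\theta f$, and the bound for $Q_\theta f$ when $\theta\le1$. Next,
\[
(\Pi_\theta f)^\xi-f^\xi=\int(f\circ h^\xi_t-f)\,\theta\psi(\theta t)\,dt.
\]
By \eqref{e:u} this family is $C\theta^{-1}$-bounded, which gives the remaining assertions.
\end{proof}

\subsection{Prescribing ergodic integrals}
The map $g_{-\log T}$ sends a horocycle arc of length $T$ to one of length $1$. The next result says that, in this rescaled picture, ergodic integrals can follow any continuous profile.

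\begin{proposition}\label{p:approx}
Let $m\ge1$ and $\eta>0$, and let $\cB$ be a compact subset of $C(M,\R)$. There are $n_0$ and $C$ with the following property. Let $b\in\cB$, $T\ge C$ and $x_1,\dots,x_m\in M$, and put $y_i=g_{-\log T}x_i$. Then there is $\phi\in E_{n_0}$ with $\|\phi\|_{C^4}\le CT^{-1/2}$ such that
\[
\Big|\int_0^{tT}\phi(h_ux_i)\,du-\big(b(h_ty_i)-b(y_i)\big)\Big|\le\eta\qquad\text{for }0\le t\le1,\ 1\le i\le m.
\]
\end{proposition}

The proof is postponed to Appendix~\ref{a:approx}.

\section{A decoupling inequality}\label{s:dec}

We first explain the guiding idea. Consider an observable which oscillates along the flow with frequency about $\theta$, and an orbit segment of length $\ell\gg\theta^{-2}$, cut into $A$ pieces. Proposition~\ref{p:approx} provides a change of $\tau$, of size about $\theta^{-1}\ell^{-1/2}$, which delays one piece by a full oscillation and hardly moves the others. When $\tau$ is averaged over a small ball, the contributions of the pieces therefore behave like independent centred random variables. They obey a Khintchine type inequality whose constant does not depend on $A$. We iterate this down to pieces of length $\theta^{-2}$. If $A$ is large, the constants accumulate only to $\ell^\eps$. This induction on scales is modelled on the one used for decoupling in harmonic analysis \cite{BD}.

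\subsection{Statement of the inequality}
For $R\ge2$ let
\[
\cA_R=\{\alpha\in[R^{-1},R]^m:\ |\alpha_i-\alpha_{i'}|\ge R^{-1}\text{ for }i\ne i'\}.
\]
Let $\alpha\in\cA_R$ and $\theta>0$. Suppose that $F_1,\dots,F_m$ are $1$-bounded families with spectra in $[-4\theta,4\theta]$, and that the spectrum of one of them avoids $(-\theta,\theta)$. After relabelling, this one is $F_1$. For $x=(x_1,\dots,x_m)\in M^m$ put
\[
S_W(\xi,x)=\int\prod_{i=1}^mF_i^\xi(h^\xi_{\alpha_it}x_i)\,dW(t).
\]
Given an integer $k\ge1$, let $\cN_r(W)$ be the norm of $S_W$ in $L^{2k}(\Omega_r\times M^m)$, for the measure $d\xi\otimes(\mu^{\tau_0})^{\otimes m}$. Finally, put $L_\theta=\max(1,\theta^{-2})$.

\begin{proposition}[Decoupling inequality]\label{p:dec}
Given $m,k,R$ and $\eps>0$, there is $n_0$ with the following property. For each $n\ge n_0$ and each positive $\tau_0\in C^4(M)$ there is $C$ such that
\[
\cN_{r_0}(W)\le C\,T^\eps\,\|W\|_{L_\theta}
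\]
for all $\alpha,\theta,F_i$ as above, all $T\ge1$ and all $W$ supported in $[0,T]$.
\end{proposition}

\subsection{One step of the induction}
It is essential that the constant $C_1$ below does not depend on $A$.

\begin{lemma}\label{l:step}
There is $C_1=C_1(\Gamma,m,k,R)\ge1$ with the following property. For every integer $A\ge2$ there is $n_0$ such that, for each $n\ge n_0$ and each positive $\tau_0\in C^4(M)$, the following holds for some $C$. Let $W$ be a measure on $[0,\ell)$, and let $W_j$ be its restriction to $I_j=[(j-1)\ell/A,j\ell/A)$. Put
\[
\rho=\theta^{-1}\ell^{-1/2},\qquad\delta=C\rho^{1/2}.
\]
If $\ell\ge C$, $\rho\le1/C$ and $r+2\delta\le2r_0$, then
\begin{equation}\label{e:step}
\cN_r(W)\le C_1\Big(\sum_{j=1}^A\cN_{r+2\delta}(W_j)^2\Big)^{1/2}+C\rho\|W\|.
\end{equation}
\end{lemma}

\begin{proof}
Put $\eta=1/(20km)$, and let $\cB$ be the set of $A$-Lipschitz functions $M\to[0,1]$. Take $n_0$ from Proposition~\ref{p:approx}. We fix $x\in M^m$ until the last step.

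\smallskip\noindent\textbf{Step 1: separating the pieces.}
Put
\[
T'=2R\ell/\bar\tau,\qquad y_i=g_{-\log T'}x_i,\qquad a_i=\alpha_i/(2R),\qquad p_{i,j}=h_{a_ij/A}\,y_i.
\]
The numbers $a_i$ are at most $1/2$. They, and the differences $|a_i-a_{i'}|$ for $i\ne i'$, are at least $1/(2R^2)$. Write $u_i(t)=u^\xi(\alpha_it,x_i)$. If $\ell$ is large enough, \eqref{e:u} shows that, for every $\xi$,
\begin{equation}\label{e:position}
0\le u_i(t)\le T'\quad\text{and}\quad d(h_{u_i(t)/T'}\,y_i,\ p_{i,j})\le1/A\qquad\text{for }t\in I_j.
\end{equation}

Call an index $j\in\{1,\dots,A\}$ \emph{exceptional} if $p_{1,j}$ is within $3/A$ of some $y_i$, or of some $p_{i,j}$ with $i\ne1$. Join two distinct indices $j,j'$ by an edge if, for some $i$,
\[
d(p_{1,j},p_{i,j'})\le3/A\qquad\text{or}\qquad d(p_{1,j'},p_{i,j})\le3/A.
\]
By \eqref{e:free}, for each $i$ a ball of radius $3/A$ contains $p_{i,j}$ for at most $1+12R^2/c_\Gamma$ values of $j$. This bounds the degree of the graph, and the number of exceptional indices of the first kind.

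For the second kind, let $i\ne1$ and suppose that $d(p_{1,j},p_{i,j})$ and $d(p_{1,j'},p_{i,j'})$ are both at most $3/A$. Apply $h_{a_1(j'-j)/A}$ to the first pair and use \eqref{e:lip}. We obtain
\[
d\big(p_{i,j'},\ h_{(a_1-a_i)(j'-j)/A}\,p_{i,j'}\big)\le C_\Gamma/A,
\]
with $C_\Gamma$ depending only on $\Gamma$. By \eqref{e:free}, this bounds $|j-j'|$ in terms of $\Gamma$ and $R$.

Hence there is $C_0=C_0(\Gamma,m,R)$ such that at most $C_0$ indices are exceptional, and the other indices split into at most $C_0$ classes which contain no edge. Fix such a class $\cJ$.

\smallskip\noindent\textbf{Step 2: the perturbations.}
For $j\in\cJ$, choose $b_j\in\cB$ equal to $1$ within distance $1/A$ of $p_{1,j}$, and equal to $0$ at distance at least $2/A$ from it. Let $\phi_j\in E$ be given by Proposition~\ref{p:approx} for $b_j$, $T'$ and $x_1,\dots,x_m$. It does not depend on $\xi$, and $\|\phi_j\|\le C\ell^{-1/2}$. Put
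\[
B_{i,j}(t)=\int_0^{u_i(t)}\phi_j(h_ux_i)\,du.
\]
The function $b_j$ vanishes at every $y_i$. So \eqref{e:position} and the choice of $\cJ$ give, for $j,j'\in\cJ$ and $t\in I_{j'}$,
\begin{equation}\label{e:B}
|B_{i,j}(t)-1|\le\eta\ \text{ if }(i,j')=(1,j),\qquad|B_{i,j}(t)|\le\eta\ \text{ otherwise.}
\end{equation}
For $z\in\R^{\cJ}$ write $|z|=\sum_j|z_j|$, and define
\[
\xi(z)=\xi+\theta^{-1}\sum_{j\in\cJ}z_j\phi_j,\qquad v_i(t,z)=\theta^{-1}\sum_{j\in\cJ}z_jB_{i,j}(t).
\]
Then $\|\xi(z)-\xi\|\le C|z|\rho$. Let $\cG=\{z:|z|\le\rho^{-1/2}\}$. If the constant in the definition of $\delta$ is large enough, then $\|\xi(z)-\xi\|\le\delta$ for $z\in\cG$.

\smallskip\noindent\textbf{Step 3: linearization.}
Let $\xi\in\Omega_{r+\delta}$, $z\in\cG$, and $t\in I_j$ with $j\in\cJ$. Write $v=v_i(t,z)$, so that $|v|\le2|z|/\theta$. By the definition of a time change, the point $q=h^\xi_{\alpha_it}x_i$ is equal to $h^{\xi(z)}_{\alpha_it+v}x_i$. Therefore
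\[
h^{\xi(z)}_{\alpha_it}x_i=h^{\xi(z)}_{-v}q=h^\xi_{-v'}q,\qquad\text{where}\quad|v-v'|\le C|v|\,\|\xi(z)-\xi\|\le C|z|^2\rho/\theta.
\]
By Bernstein's inequality, the derivative of $F_i^\xi$ along $(h^\xi_t)$ is at most $4\theta$ in modulus. Since $F_i$ is $1$-bounded, we get
\begin{equation}\label{e:lin}
\big|F_i^{\xi(z)}(h^{\xi(z)}_{\alpha_it}x_i)-F_i^\xi(h^\xi_{\alpha_it-v_i(t,z)}x_i)\big|\le C(1+|z|)^2\rho.
\end{equation}
For $j\in\cJ$ and \emph{all} $z\in\R^{\cJ}$, define
\[
Y_j(z)=\int_{I_j}\prod_{i=1}^mF_i^\xi(h^\xi_{\alpha_it-v_i(t,z)}x_i)\,dW(t).
\]
Fix a Schwartz probability density $\chi$ on $\R$ whose Fourier transform is supported in $[-\frac12,\frac12]$. Let $\PP$ be the corresponding product measure on $\R^{\cJ}$. All moments of $|z|$ are bounded in terms of $A$. Hence $\PP(\cG^c)\le C\rho^{2k}$, and $\PP(\cG)\ge1/2$ when $\rho$ is small. Since $|Y_j|\le\|W_j\|$, it follows from \eqref{e:lin} that
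\begin{equation}\label{e:lin2}
\big\|\one_{\cG}(z)S_{W_j}(\xi(z),x)-Y_j(z)\big\|_{L^{2k}(\PP)}\le C\rho\|W_j\|.
\end{equation}

\smallskip\noindent\textbf{Step 4: orthogonality.}
We claim that
\[
\int Y_{j_1}\cdots Y_{j_k}\,\overline{Y_{j_{k+1}}\cdots Y_{j_{2k}}}\,d\PP=0
\]
whenever some index $j$ occurs exactly once among $j_1,\dots,j_{2k}$. Indeed, fix the $2k$ variables of integration with respect to $W$, and fix all coordinates of $z$ except $z_j$. The integrand is then a product of $2km$ bounded functions of $z_j$. By \eqref{e:B}, one of them has Fourier transform supported outside $(-1+\eta,1-\eta)$, and each of the others has Fourier transform supported in $[-4\eta,4\eta]$. The Fourier transform of the product is thus supported at distance at least $1-8km\eta=3/5$ from the origin. Its integral against $\chi$ vanishes, which proves the claim.

Now expand $\int|\sum_jY_j|^{2k}d\PP$, and group the remaining terms according to which of the indices coincide. This gives partitions of $\{1,\dots,2k\}$ into blocks of size $e\ge2$. We bound each term by H\"older's inequality, and use $\sum_jc_j^e\le(\sum_jc_j^2)^{e/2}$ for $c_j\ge0$ on each block. The result is
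\begin{equation}\label{e:khin}
\Big\|\sum_{j\in\cJ}Y_j\Big\|_{L^{2k}(\PP)}\le C_k\Big(\sum_{j\in\cJ}\|Y_j\|_{L^{2k}(\PP)}^2\Big)^{1/2},
\end{equation}
where $C_k$ depends only on $k$.

\smallskip\noindent\textbf{Step 5: averaging over the time change.}
By \eqref{e:lin2} and \eqref{e:khin}, for every $\xi\in\Omega_{r+\delta}$,
\[
\Big\|\one_{\cG}\sum_{j\in\cJ}S_{W_j}(\xi(z),x)\Big\|_{L^{2k}(\PP)}\le C_k\Big(\sum_{j\in\cJ}\big\|\one_{\cG}S_{W_j}(\xi(z),x)\big\|^2_{L^{2k}(\PP)}\Big)^{1/2}+C\rho\|W\|.
\]
Take the $L^{2k}$ norm over $\xi\in\Omega_{r+\delta}$, using Minkowski's inequality on the right. For fixed $z\in\cG$, the map $\xi\mapsto\xi(z)$ is a translation by a vector of norm at most $\delta$. So the image of $\Omega_{r+\delta}$ contains $\Omega_r$ and is contained in $\Omega_{r+2\delta}$. As $\PP(\cG)\ge1/2$, we obtain
\[
\Big\|\sum_{j\in\cJ}S_{W_j}(\cdot,x)\Big\|_{L^{2k}(\Omega_r)}\le2C_k\Big(\sum_{j=1}^A\|S_{W_j}(\cdot,x)\|^2_{L^{2k}(\Omega_{r+2\delta})}\Big)^{1/2}+C\rho\|W\|.
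\]
Sum over the classes, and add the exceptional indices by the triangle inequality. This gives the same bound for $\|S_W(\cdot,x)\|_{L^{2k}(\Omega_r)}$, with $C_1=C_0(2C_k+1)$ in place of $2C_k$. The choices made in Steps 1 and 2 no longer appear in it. Taking the $L^{2k}$ norm over $x$, and using Minkowski's inequality again, we get \eqref{e:step}.
\end{proof}

\subsection{Proof of the decoupling inequality}
\begin{proof}[Proof of Proposition~\ref{p:dec}]
Choose $A$ with $A^\eps\ge4C_1$, and take $n_0$ from Lemma~\ref{l:step}. Let $L=C_2L_\theta$, where $C_2$ is a large integer, and put $\ell_q=A^qL$. The values of $\rho$ and $\delta$ at the scale $\ell_q$ satisfy
\[
\rho_q\le(C_2A^q)^{-1/2},\qquad\delta_q\le C(C_2A^q)^{-1/4}.
\]
We can therefore choose $C_2$, independently of $\theta$, so that Lemma~\ref{l:step} applies at every scale $\ell_q$ and
\[
r_q:=2r_0-2(\delta_1+\dots+\delta_q)\ge r_0\qquad\text{for all }q\ge1.
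\]
Let $K_0$ be the least constant such that $\cN_{2r_0}(W)\le K_0\|W\|_L$ for all $W$ on $[0,L)$. For $q\ge1$, let $K_q$ be the least constant such that $\cN_{r_q}(W)\le K_q\|W\|_L$ for all $W$ on $[0,\ell_q)$. Trivially $K_0\le C$.

For each $\xi$, the flow $(h^\xi_{\alpha_1t}\times\dots\times h^\xi_{\alpha_mt})$ preserves $(\mu^\xi)^{\otimes m}$. By \eqref{e:density}, this measure is within a factor $2$ of $(\mu^{\tau_0})^{\otimes m}$. So translating $W$ changes $\cN_r(W)$ by a factor of at most $2$. Translating by a multiple of $L$ does not change $\|W\|_L$. For $W$ on $[0,\ell_q)$ we also have
\[
\sum_j\|W_j\|_L^2=\|W\|_L^2,\qquad\rho_q\|W\|\le\rho_qA^{q/2}\|W\|_L\le\|W\|_L.
\]
Hence \eqref{e:step} gives $K_q\le2C_1K_{q-1}+C$, and so $K_q\le C(4C_1)^q\le CA^{q\eps}$. Take the least $q$ with $\ell_q>T$. Then $A^q\le AT$. Since $\|W\|_L\le C_2^{1/2}\|W\|_{L_\theta}$, the proposition follows.
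\end{proof}

\section{Estimates for all starting points (proof of Theorem~\ref{t:main})}\label{s:main}

We first sum over frequencies. We then pass from high moments to a supremum, in the manner of Salem and Zygmund \cite{SZ}. The second step is possible because nearby orbits diverge only polynomially.

Fix $m$, $R$, $\eps\in(0,1/2)$ and $D\ge1$. Put $\eps'=\eps/6$, and choose $k$ and $\sigma'$ so that
\[
k\eps'\ge8m,\qquad k\eps\ge2D+2,\qquad m(\sigma'-\sigma)\le\eps'.
\]
Take $n$ so large that $\dim E_n>D$ and that Proposition~\ref{p:dec} holds with the parameters $m,k,2R,\eps'$. Let $\tau_0\in C^4(M)$ be positive.

\begin{lemma}\label{l:sup}
Let $\|f_i\|_{C^4}\le1$, and let $W$ be supported in $[0,T]$, with $T\ge1$ and $[W]_m\le1$. Put
\[
S(\xi,x,\alpha)=\int\prod_{i=1}^mf_i^\xi(h^\xi_{\alpha_it}x_i)\,dW(t),\qquad S^*(\xi)=\sup_{x\in M^m,\ \alpha\in\cA_R}|S(\xi,x,\alpha)|.
\]
Then $\|S^*\|_{L^{2k}(\Omega_{r_0})}\le CT^{\eps/2}$, and $S^*$ is $CT^2$-Lipschitz on $\Omega_{r_0}$.
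\end{lemma}

\begin{proof}
By Lemma~\ref{l:LP}, we have the uniformly convergent telescoping series
\[
\bigotimes_{i=1}^mf_i^\xi=\sum_{\theta\in2^\Z}\ \sum_{i=1}^m\ \bigotimes_{i'<i}(\Pi_{2\theta}f_{i'})^\xi\otimes(Q_\theta f_i)^\xi\otimes\bigotimes_{i'>i}(\Pi_\theta f_{i'})^\xi.
\]
After normalizing its factors, each term satisfies the assumptions of Proposition~\ref{p:dec}. Hence, for every $\alpha\in\cA_{2R}$,
\[
\|S(\cdot,\cdot,\alpha)\|_{L^{2k}(\Omega_{r_0}\times M^m)}\le CT^{\eps'}\sum_{\theta\in2^\Z}\min(\theta^{-1},\theta^{m(1-\sigma')})\,\|W\|_{L_\theta}.
\]
For $\theta\ge1$ we use $\|W\|_1\le1$. For $T^{-1/2}\le\theta<1$ we use $\|W\|_{L_\theta}\le L_\theta^{m\kappa}=\theta^{-m(1-\sigma)}$. For $\theta<T^{-1/2}$ we use $\|W\|_{L_\theta}\le\|W\|\le2\|W\|_T\le2T^{m\kappa}$. The sum is then at most $CT^{m(\sigma'-\sigma)/2}$, so the norm above is at most $CT^{2\eps'}$.

We have $\|W\|\le(2T)^{1/2}\|W\|_1\le(2T)^{1/2}$. By \eqref{e:lip2}, the function $S$ is $CT^4$-Lipschitz in $(x,\alpha)$. If $S^*(\xi)\ge1$, it follows that $|S|\ge S^*(\xi)/2$ on a ball of radius $C^{-1}T^{-4}$ in the $4m$-dimensional space $M^m\times\cA_{2R}$. Therefore
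\[
S^*(\xi)\le1+CT^{8m/k}\,\|S(\xi,\cdot,\cdot)\|_{L^{2k}(M^m\times\cA_{2R})}.
\]
Taking the $L^{2k}$ norm in $\xi$, we get $\|S^*\|_{L^{2k}(\Omega_{r_0})}\le CT^{3\eps'}$. The Lipschitz bound in $\xi$ follows from \eqref{e:u} and the bound for $\|W\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\cT=\cT(m,R,\eps)$ be the set of positive $\tau\in C^4(M)$ for which no constant $C$ makes \eqref{e:main} true for all $\alpha\in\cA_R$. The set on which a given constant works is relatively closed, so $\cT$ is Borel. Countably many triples $(m,R,\eps)$ suffice for the theorem, so we must show that each $\cT$ has infinite codimension.

Given $D$, choose $n$ as above. The positive functions in a translate of $E=E_n$ are covered by countably many balls $\tau_0+\Omega_{r_0/2}$ with $\tau_0$ positive. It is enough to bound the dimension of $\cT$ in one of these balls. We may assume that $[W_j]_m=1$ for all $j$.

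Let $(e_l)_{l\ge1}$ be an orthonormal basis of Laplace eigenfunctions on the $3$-manifold $M$, with increasing eigenvalues. Weyl's law and the Sobolev embedding give
\begin{equation}\label{e:basis}
\|e_l\|_{C^4}\le Cl^2,\qquad|\langle f,e_l\rangle|\le Cl^{-4}\|f\|_{C^{12}}.
\end{equation}
For $j\ge1$ and $\mathbf l\in\N^m$, let $S^*_{j,\mathbf l}$ be the function of Lemma~\ref{l:sup} for $W=W_j$ and $f_i=e_{l_i}/\|e_{l_i}\|_{C^4}$. Put
\[
H=H_{j,\mathbf l}=jT_j\,l_1\cdots l_m,\qquad\mathcal E_{j,\mathbf l}=\{\xi\in\Omega_{r_0/2}:\ S^*_{j,\mathbf l}(\xi)>H^\eps\}.
\]
By the Lipschitz bound, $S^*_{j,\mathbf l}>H^\eps/2$ on the $C^{-1}H^{-2}$-neighbourhood of $\mathcal E_{j,\mathbf l}$. By Markov's inequality, this neighbourhood has measure at most $CH^{-k\eps}$. So $\mathcal E_{j,\mathbf l}$ is covered by at most $CH^{2\dim E-k\eps}$ balls of radius $H^{-2}$. The sum of the $(\dim E-D)$-th powers of their radii is at most
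\[
CH^{2D-k\eps}\le C(j\,l_1\cdots l_m)^{-2},
\]
which is summable over $j$ and $\mathbf l$. Hence the set of $\xi$ which lie in infinitely many $\mathcal E_{j,\mathbf l}$ has Hausdorff dimension at most $\dim E-D$.

For every other $\xi\in\Omega_{r_0/2}$ there is $C(\xi)$ such that $S^*_{j,\mathbf l}(\xi)\le C(\xi)H_{j,\mathbf l}^\eps$ for all $j$ and $\mathbf l$. Given $f_i\in C^{12}(M)$, expand $f_i^\xi=\sum_l\langle f_i,e_l\rangle e_l^\xi$ and use \eqref{e:basis}. Since $\sum_ll^{-4+2+\eps}<\infty$, we obtain \eqref{e:main}. Thus $\tau_\xi\notin\cT$.
\end{proof}

\section{Primes and polynomial times (proof of Theorem~\ref{t:primes})}\label{s:primes}

Fix an integer $d_0$, and let $w$ be either the constant function $1$ or the indicator function of the primes. It suffices to estimate $\sum_{n\le N}w(n)f(h^\tau_{P(n)}x)$ when $d\le d_0$, $\mu^\tau(f)=0$ and $N$ is large in terms of $P$ and $d_0$.

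For $N>d_0$ let $\mathcal P_N$ consist of the following functions:
\begin{itemize}
\item the polynomials of degree at most $d_0$ with coefficients in $N^{-d_0-2}\Z\cap[-N,N]$;
\item the powers $n^{d'}$ with $d'\in N^{-d_0-2}\Z\cap[1,d_0]$.
\end{itemize}
On $\{1,\dots,N\}$ they are all bounded by $N^{d_0+2}$. For $P'\in\mathcal P_N$ put
\[
W_{N,P'}=\sum_{n\le N}w(n)\,\delta_{P'(n)+N^{d_0+2}}.
\]
List these measures in order of increasing $N$. Then $jT_j\le N^{C(d_0)}$. We apply Theorem~\ref{t:main} to this sequence, with $m=1$ and $\alpha_1=1$. Since the estimate holds for all $x$, the translation by $N^{d_0+2}$ plays no role.

Given $P$ and a large $N$, there is $P'\in\mathcal P_N$ with $|P(n)-P'(n)|\le1/N$ for $n\le N$. Replacing $P$ by $P'$ changes the sum by $O(\|f\|_{C^1})$. It remains to show that $W=W_{N,P'}$ satisfies
\begin{equation}\label{e:poly}
[W]_1\le C_P\,N^{\max(1/2,\,1-d\kappa)}.
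\end{equation}
The number $\|W\|_L^2$ is at most the number of pairs $n,n'\le N$ with $|P(n)-P(n')|\le3L$. There are $n_P$ and $c_P>0$ such that
\[
|P(n)-P(n')|\ge c_P(n-n')n^{d-1}\qquad\text{for }n\ge n'\ge n_P.
\]
Also $\min(n,Ln^{1-d})\le n^{1-2\kappa}(Ln^{1-d})^{2\kappa}=L^{2\kappa}n^{1-2d\kappa}$. Therefore
\[
\|W\|_L^2\le C_P\sum_{n\le N}\big(1+\min(n,Ln^{1-d})\big)\le2C_P\,L^{2\kappa}\big(N+N^{2-2d\kappa}\big).
\]
This proves \eqref{e:poly}. Taking the union of the exceptional sets over $d_0$ and over the two choices of $w$ completes the proof.\qed

\section{Effective disjointness of rescalings (proof of Theorem~\ref{t:resc})}\label{s:resc}

We may assume that $T$ is an integer. Apply Theorem~\ref{t:main} with $W_j$ the Lebesgue measure on $[0,j]$. Write each $f_i$ as the sum of $\mu^\tau(f_i)$ and a function of mean zero, and expand the product.

The constant term gives $T\prod_i\mu^\tau(f_i)$. By \eqref{e:I}, a term with exactly one factor of mean zero contributes $O(T^{\sigma'})$, for any $\sigma'>\sigma$. For a term with $m'\ge2$ such factors we use \eqref{e:main}. Since $\|W_T\|_L^2\le T\min(L,T)$ and $2\kappa\le1/2$,
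\[
[W_T]_{m'}\le[W_T]_2\le T^{1/2}\sup_{L\ge1}\min(L,T)^{1/2-2\kappa}=T^{1-2\kappa}=T^\sigma.
\]
So these terms contribute $O(T^{\sigma+\eps})$. All implied constants are proportional to $\prod_i\|f_i\|_{C^{12}}$, and the theorem follows.\qed

\section{M\"obius orthogonality and other weights (proof of Corollary~\ref{c:weights})}\label{s:mob}

List the measures $W_{K,N}=\sum_{K<n\le N}w(n)\delta_n$ in order of increasing $N$, so that $jT_j\le N^3$. Put $V=\|W_{K,N}\|$. An interval $[lL,(l+1)L)$ with $L\ge1$ contains at most $2L$ integers. Hence $\|W_{K,N}\|_L^2\le2V\min(L,V)$, and
\[
[W_{K,N}]_1\le(2V)^{1/2}\sup_{L\ge1}\min(L,V)^{1/2-\kappa}\le2V^{1-\kappa}.
\]
The corollary is now Theorem~\ref{t:main} with $m=1$ and $\alpha_1=t$.\qed

\appendix
\section{Ergodic integrals of eigenfunctions (proof of Proposition~\ref{p:approx})}\label{a:approx}

The cocycles $\beta_j$ constructed below are instances of the limit cocycles of Bufetov and Forni \cite{BF}. We obtain them from a differential equation, following the method of Ratner as developed by Ravotti \cite{Rav}. What we need in addition is that they span a dense subspace on any finite union of arcs (Lemma~\ref{l:complete}). This is related to the Kuznecov sum formula for periods of eigenfunctions \cite{Ze}. If $\Gamma$ has torsion, functions on $\Sigma$ are regarded as invariant functions on a finite cover which is a manifold.

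\subsection{The limit cocycles}
For $y\in M$, the map which sends $t+ie^{-s}$ to the projection of $g_sh_ty$ in $\Sigma$ is a locally isometric parametrization by the upper half-plane. In these coordinates the Laplacian is $e^{-2s}\partial_t^2+\partial_s^2+\partial_s$.

Put $\Phi_j=\varphi_j-i\nu_j^{-1}(X+\frac12)\varphi_j$. For a bounded, compactly supported function $c$ on $\R$, let
\[
Z_j(s;y,c)=e^{(1/2-i\nu_j)s}\int c(t)\,\Phi_j(g_sh_ty)\,dt.
\]
If $J(s)=e^{s/2}\int c(t)\varphi_j(g_sh_ty)\,dt$, then $Z_j=e^{-i\nu_js}(J-iJ'/\nu_j)$. The eigenvalue equation gives
\[
J''+\nu_j^2J=-e^{-3s/2}\int c(t)\,\partial_t^2\big[\varphi_j(g_sh_ty)\big]\,dt.
\]
Consequently
\begin{equation}\label{e:ode}
\partial_sZ_j(s;y,c)=\frac{i}{\nu_j}\,e^{-(3/2+i\nu_j)s}\int c(t)\,\partial_t^2\big[\varphi_j(g_sh_ty)\big]\,dt.
\end{equation}
Take $c=\one_{[0,t]}$, with the usual orientation when $t<0$. The integral in \eqref{e:ode} is then a difference of two first derivatives in $t$, each of size $O_j(e^s)$. So $\partial_sZ_j=O_j(e^{-s/2})$, and $Z_j$ converges as $s\to\infty$, uniformly in $y$ and $t$. The limit $\beta_j(y,t)$ is continuous. Substituting $T=e^s$, we find
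\begin{equation}\label{e:asymp}
\int_0^{tT}\Phi_j(h_ug_{\log T}y)\,du=T^{1/2+i\nu_j}\beta_j(y,t)+O_j(1)\qquad(T\ge1).
\end{equation}
It follows that
\begin{equation}\label{e:scal}
\beta_j(y,t+t')=\beta_j(y,t)+\beta_j(h_ty,t'),\qquad\beta_j(y,t)=e^{-(1/2+i\nu_j)s}\beta_j(g_sy,e^st).
\end{equation}
For a compactly supported $c$ of bounded variation, integration by parts shows that $Z_j(s;y,c)$ converges to
\[
\beta_j(y;c):=-\int\beta_j(y,t)\,dc(t).
\]

\subsection{Bounds on spectral windows}
For a sequence $a=(a_j)$ and $\Lambda\ge1$, write
\[
|a|_\Lambda=\Big(\sum_{\Lambda\le\nu_j<2\Lambda}|a_j|^2\Big)^{1/2}.
\]
We write $Z$ and $\beta$ for the sequences $(Z_j)$ and $(\beta_j)$.

\begin{lemma}\label{l:windows}
There is $C$ such that, for all $y\in M$, $t\in\R$, $\Lambda\ge1$ and all $c$ supported in $[-2,2]$,
\begin{align}
|Z(0;y,c)|_\Lambda&\le C\Lambda^{1/2}\|c\|_{L^2},\label{e:w1}\\
|\beta(y;c)-Z(0;y,c)|_\Lambda&\le C\|c''\|_{L^1}\qquad\text{if }c\in C^2(\R),\label{e:w2}\\
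|\beta(y,t)|_\Lambda&\le C\Lambda^{1/2}|t|^{1/2}.\label{e:w3}
\end{align}
\end{lemma}

\begin{proof}
Integrating $\partial_s|F|^2$ over $0\le s\le1$ in the coordinates above, we get the trace inequality
\[
\int_{-2}^2|F(h_ty)|^2dt\le C\|F\|_{L^2(\Sigma)}\|F\|_{H^1(\Sigma)}.
\]
Let $a$ be a unit vector supported in the window $\Lambda\le\nu_j<2\Lambda$. Put $F_1=\sum a_j\varphi_j$ and $F_2=\sum a_j\nu_j^{-1}\varphi_j$. Then
\[
\sum_ja_jZ_j(0;y,c)=\int c(t)\big(F_1-i(X+\tfrac12)F_2\big)(h_ty)\,dt.
\]
We have $|XF_2|\le|\nabla F_2|$. The trace inequality, applied to $F_1$, $F_2$ and $|\nabla F_2|$, bounds the right-hand side by $C\Lambda^{1/2}\|c\|_{L^2}$. This is \eqref{e:w1}.

By the local Weyl law, $|(\varphi_j(y))_j|_\Lambda\le C\Lambda$ uniformly in $y$. Integrate \eqref{e:ode} twice by parts in $t$, and then integrate over $s\ge0$. Since $\nu_j\ge\Lambda$, Minkowski's inequality gives \eqref{e:w2}.

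By \eqref{e:w1} and \eqref{e:w2}, we have $|\beta(y;c)|_\Lambda\le C\Lambda^{1/2}\|c\|_{C^2}$. Let $\zeta$ be a smooth function equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put
\[
c_l(t)=1-\zeta(2^lt)-\zeta(2^l(1-t)).
\]
Then $c_{l+1}-c_l$ is a sum of two translates of fixed bump functions, both compressed by the factor $2^l$. By \eqref{e:scal}, we get $|\beta(y;c_{l+1}-c_l)|_\Lambda\le C\Lambda^{1/2}2^{-l/2}$. By continuity, $\beta_j(y;c_l)\to\beta_j(y,1)$ as $l\to\infty$. Summing over $l$ proves \eqref{e:w3} for $t=1$, and \eqref{e:scal} gives it for all $t$.
\end{proof}

\subsection{Completeness}

\begin{lemma}\label{l:complete}
Let $y_1,\dots,y_m\in M$ and $b\in C(M,\R)$. Then the element $\big(t\mapsto b(h_ty_i)-b(y_i)\big)_{i\le m}$ of $C([0,1],\R)^m$ lies in the closed real span of the elements
\[
\big(\Re\beta_j(y_i,\cdot)\big)_{i\le m}\quad\text{and}\quad\big(\Im\beta_j(y_i,\cdot)\big)_{i\le m},\qquad j\ge1.
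\]
\end{lemma}

\begin{proof}
We may assume that $b$ is smooth. We use the Hahn--Banach theorem. Let $\gamma_1,\dots,\gamma_m$ be real measures on $[0,1]$ which annihilate the span. Put $c_i(t)=\gamma_i((t,1])$ for $t\in[0,1]$, and $c_i=0$ elsewhere. These functions have bounded variation, and
\begin{equation}\label{e:vanish}
\sum_i\beta_j(y_i;c_i)=\sum_i\int\beta_j(y_i,t)\,d\gamma_i(t)=0\qquad\text{for all }j.
\end{equation}
Define a signed measure $\omega$ on $M$ by $\omega(F)=\sum_i\int c_i(t)F(h_ty_i)\,dt$. If $U$ is the generator of $(h_t)$, then
\[
\sum_i\int\big(b(h_ty_i)-b(y_i)\big)\,d\gamma_i(t)=\omega(Ub).
\]
So it suffices to prove that $\omega=0$.

Let $c_i^\delta$ be a mollification of $c_i$ at the scale $\delta\le1$. With constants which now depend on the $c_i$, we have
\[
\|c_i-c_i^\delta\|_{L^2}\le C\delta^{1/2},\qquad\|(c_i^\delta)''\|_{L^1}\le C\delta^{-1}.
\]
The difference $\beta(y_i;c_i)-\beta(y_i;c_i^\delta)$ is an average over $|v|\le\delta$ of $\int\beta(h_ty_i,v)\,dc_i(t)$. By \eqref{e:w3}, its norm $|\cdot|_\Lambda$ is at most $C(\Lambda\delta)^{1/2}$. Apply \eqref{e:w1} to $c_i-c_i^\delta$, and \eqref{e:w2} to $c_i^\delta$. Together with \eqref{e:vanish}, these bounds give
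\[
\Big|\sum_iZ(0;y_i,c_i)\Big|_\Lambda\le C\big((\Lambda\delta)^{1/2}+\delta^{-1}\big).
\]
Choose $\delta=\Lambda^{-1/3}$. Since $\omega(\varphi_j)=\Re\sum_iZ_j(0;y_i,c_i)$, we obtain $|(\omega(\varphi_j))_j|_\Lambda\le C\Lambda^{1/3}$. Only finitely many basis eigenfunctions on $\Sigma$ are missing from the list $(\varphi_j)$. Summing over dyadic $\Lambda$, we conclude that the projection $\bar\omega$ of $\omega$ to $\Sigma$ belongs to $H^{-2/5}(\Sigma)$.

On the other hand, $\bar\omega$ is supported on a finite union $\mathcal C$ of smooth arcs. For $F\in C^\infty(\Sigma)$ and small $r>0$, let
\[
F_r=F\cdot\max\big(0,\,1-\operatorname{dist}(\cdot,\mathcal C)/r\big).
\]
Then $\|F_r\|_{L^2}=O(r^{1/2})$ and $\|F_r\|_{H^1}=O(r^{-1/2})$, so $\|F_r\|_{H^{2/5}}=O(r^{1/10})$. Hence $\bar\omega(F)=\bar\omega(F_r)\to0$ as $r\to0$, which shows that $\bar\omega=0$.

Finally, two distinct horocycles in the hyperbolic plane meet in at most two points. So the projection $M\to\Sigma$ is injective on $\bigcup_ih_{[0,1]}y_i$ outside a finite set. As $\omega$ has no atoms, we conclude that $\omega=0$.
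\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:approx}]
By Lemma~\ref{l:complete}, for each $(b,y_1,\dots,y_m)\in\cB\times M^m$ there is a finitely supported complex sequence $(z_j)$ such that
\[
\max_{i\le m}\ \max_{0\le t\le1}\Big|\Re\sum_jz_j\beta_j(y_i,t)-\big(b(h_ty_i)-b(y_i)\big)\Big|<\eta/2.
\]
By continuity, the same sequence works in a neighbourhood of this point. Since $\cB\times M^m$ is compact, finitely many sequences suffice. They are all supported in $\{1,\dots,n_0\}$ for some $n_0$.

Given $b$, $T$ and $x_1,\dots,x_m$, take one of these sequences which works for $y_i=g_{-\log T}x_i$, and put
\[
\phi=\Re\sum_jz_j\,T^{-1/2-i\nu_j}\Phi_j\in E_{n_0}.
\]
Then $\|\phi\|_{C^4}\le CT^{-1/2}$. By \eqref{e:asymp},
\[
\int_0^{tT}\phi(h_ux_i)\,du=\Re\sum_jz_j\beta_j(y_i,t)+O(T^{-1/2}),
\]
and the error is at most $\eta/2$ once $T$ is large.
\end{proof}

\end{document}
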